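\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}\newcommand{\CO}{\mathcal O}\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}\newcommand{\cG}{\mathcal G}\newcommand{\cX}{\mathcal X}
\newcommand{\gN}{\mathfrak N}\newcommand{\m}{\mathfrak m}\newcommand{\q}{\mathfrak q}
\newcommand{\x}{\mathbf x}\newcommand{\y}{\mathbf y}\newcommand{\Nm}{\mathrm N}
\newcommand{\rb}{\bar\rho}\newcommand{\BM}{\mathrm{BM}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
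\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\ad}{ad}

\title[Lifts of Torsion Bianchi Modular Forms]{Theta Lifts of Torsion Bianchi Modular Forms and Applications to Paramodularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Berger, Demb\'el\'e, Pacetti and \c{S}eng\"un lift Bianchi newforms of weight $k$ to Siegel modular forms of weight $(k,2)$. We extend their lift to Hecke eigenclasses modulo $p$, which need not come from characteristic zero. For a split prime $p\ge7$, an even weight $k\le p+1$ and a class with large Galois image, we construct a Siegel cusp form modulo $p$ of weight $(k,2)$ whose Galois representation is induced from that of the class. Under a genericity condition at the bad primes, this form can be taken paramodular, of level equal to its Artin conductor.
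\end{abstract}

\maketitle

\section{\bf Introduction}

Let $K$ be an imaginary quadratic field of discriminant $D$. If automorphic induction extends to torsion cohomology classes, then the next statement should be true. (Its terms are explained in Sections~\ref{sec:bianchi} and~\ref{sec:siegel}.)

\begin{conj}\label{conj}
Let $f$ be a Bianchi eigenclass modulo $p$ of even weight $k\le p+1$, level $\gN$ and trivial central character, where $p\nmid 2D\Nm(\gN)$. If $\Ind_K^\Q\rb_f$ is irreducible, then it is the Galois representation of a Siegel cusp eigenform over $\overline\F_p$ of weight $(k,2)$ and paramodular level $D^2\Nm(\gN)$.
\end{conj}

When $f$ is the reduction of a newform, this follows from the main theorem of Berger, Demb\'el\'e, Pacetti and \c{S}eng\"un \cite[Theorem~4.1]{BDPS}, which builds on \cite{HST,JLR,Ta}. The picture in characteristic zero is now clear. The temperedness assumed in \cite{BDPS} is proved in \cite{BCGNT}, and the lift can also be obtained from Arthur's classification \cite{Mok}.

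However, Bianchi groups have a great deal of torsion in their cohomology \cite{Sen}, and these methods say nothing about it. Scholze \cite{Sch} attaches Galois representations to torsion classes through congruences with forms of large regular weight on $\mathrm U(2,2)$. This produces no Siegel modular form. Moreover, no general way is known of passing from regular to irregular weight for Siegel modular forms modulo $p$ (see \cite[Section~1.2]{BCGP}).

This paper has two results. First, let $p\ge7$ be split in $K$ and let $\rb_f$ have large image. We prove that $f$ lifts to a Siegel cusp eigenform modulo $p$ of weight exactly $(k,2)$ and level prime to $p$ (Theorem~\ref{thm:main}). The form comes from the generating series of geodesics of Kudla and Millson \cite{KM,FM}, read in integral homology. The main difficulty is to show that this series is not zero. In characteristic zero one uses the value of a complex $L$-function, and a torsion class has none. We restrict $f$ to a modular curve instead. A patching argument turns the problem into one about classical newforms of weight $2$, which we solve by raising the level until a Selmer group becomes finite.

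Second, we determine the level. The lift can be taken unramified outside $D\Nm(\gN)$. If the remaining primes satisfy a genericity condition, it can be taken paramodular of level $D^2\Nm(\mathfrak f)$, where $\mathfrak f$ is the Artin conductor of $\rb_f$ (Theorem~\ref{thm:para}). We do not prove Conjecture~\ref{conj} in full: inert or small $p$, small images and non-generic bad primes are not covered.

Sections~\ref{sec:bianchi} and~\ref{sec:siegel} contain what we need about Bianchi and Siegel modular forms. The lift is constructed in Section~\ref{sec:lifting}, and its level is treated in Section~\ref{sec:para}.

\section{\bf Background on Bianchi modular forms}\label{sec:bianchi}

Throughout, $p\ge7$ is a prime which splits in $K$, the integer $k$ is even with $2\le k\le p+1$, and $j=k-2$. We write $\chi_K$ for the character of $K/\Q$ and $\bar\epsilon$ for the cyclotomic character modulo $p$. Let $E/\Q_p$ be a finite extension, with ring of integers $\CO$, uniformiser $\varpi$ and residue field $\F$. We enlarge $E$ when necessary and fix an isomorphism $\overline\Q_p\simeq\C$.

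\subsection{Bianchi eigenclasses}
Let $\HH$ be hyperbolic $3$-space. A \emph{level} is an open subgroup $U=\prod_\ell U_\ell$ of a conjugate of $\PGL_2(\widehat\CO_K)$ such that $U_p=\PGL_2(\Z_p)^2$ and $\PGL_2(K)$ acts freely on $\HH\times\PGL_2(\A_K^f)/U$. The quotient is a $3$-manifold $Y_U$. The representation
$$W=(\Sym^j\CO^2\otimes{\det}^{-j/2})\boxtimes(\Sym^j\CO^2\otimes{\det}^{-j/2})$$
of $U_p$ defines a local system on it. As $j<p$, it is self-dual and $W_\F=W\otimes\F$ is irreducible. The Hecke operator $T_\q$ is $\Nm(\q)^{j/2}$ times the usual double coset operator.

Let $\gN$ be an ideal prime to $p$, and let $Y_0(\gN)$ be the orbifold defined in the same way by $U_0(\gN)$. A \emph{Bianchi eigenclass} modulo $p$ of weight $k$, level $\gN$ and trivial central character is a non-zero $f\in H^1(Y_0(\gN),W_\F)$ with $T_\q f=a_\q f$ for all $\q\nmid pD\Nm(\gN)$.

\subsection{Galois representations}
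By \cite{Sch} there is a semisimple representation $\rb=\rb_f:G_K\to\GL_2(\F)$, unramified outside $pD\Nm(\gN)$, such that $\Frob_\q$ has characteristic polynomial $X^2-a_\q X+\Nm(\q)^{k-1}$. Let $\rb^c$ be its conjugate under $\mathrm{Gal}(K/\Q)$, and put $\bar r=\Ind_K^\Q\rb$. From now on we assume:
\begin{itemize}
\item[(H)] The image of $\rb$ contains a conjugate of $\SL_2(\F_p)$, and $\rb^c$ is not a twist of $\tau\circ\rb$ for any automorphism $\tau$ of $\F$.
\end{itemize}
The second condition takes the place of the assumption in \cite{BDPS} that the form is not Galois-invariant. By the theorems of Dickson and Goursat, there is a subfield $\F_0\subset\F$ such that, in suitable bases, the image of $\rb\times\rb^c$ lies between $\SL_2(\F_0)^2$ and $(\F^\times\GL_2(\F_0))^2$.

Fix $g_0\in\SL_2(\F_p)$ of order $p+1$. A prime $q\nmid pD\Nm(\gN)$ is \emph{auxiliary} if $q\equiv1$ or $4\bmod p$, if $q=\q\bar\q$ splits in $K$, and if $\rb(\Frob_\q)$ and $\rb(\Frob_{\bar\q})$ are conjugate to scalar multiples of $g_0$ and $g_0^2$.

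\begin{lem}\label{lem:aux}
\begin{enumerate}
\item[(a)] If $q$ is auxiliary, then $a_\q\ne\pm a_{\bar\q}$, and $\bar r(\Frob_q)$ has four distinct eigenvalues, no two of which have ratio $q$.
\item[(b)] Let $K'/K$ be a finite Galois extension which meets the field cut out by $\rb\times\rb^c$ in a solvable extension of $K$. Let $\gamma\in G_K$ be a product of squares with $\bar\epsilon(\gamma)\in\{1,4\}$. Then $\Frob_\q=\gamma$ on $K'$ for infinitely many auxiliary primes $q$.
\end{enumerate}
\end{lem}

\begin{proof}
The eigenvalues are $\lambda\alpha^{\pm1}$ and $\lambda'\alpha^{\pm2}$, where $\lambda'=\pm\lambda$ and $\alpha$ has order $p+1\ge8$. For either sign their ratios are non-trivial $(p+1)$-th roots of unity, so they differ from $1$ and $4$. This gives (a). In (b), the projective image of $\gamma$ lies in $\mathrm{PSL}_2(\F_0)^2$, and the image of $G_{K'(\zeta_p)}$ contains $\SL_2(\F_0)^2$. So we may adjust $\gamma$ by an element of $G_{K'(\zeta_p)}$ and apply Chebotarev's theorem.
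\end{proof}

\subsection{Connections with homology}\label{sec:homology}
Let $\m$ be the maximal ideal of the Hecke algebra determined by $f$. For local systems coming from representations of $U$, the boundary cohomology, $H^0$ and $H^3$ are Eisenstein, so they vanish after localising at $\m$ (see \cite[Section~5]{CG} and \cite[Section~2.4]{ACC}). Hence $H^1(Y_U,-)_\m$ is left exact and $H^2(Y_U,-)_\m$ is right exact. In particular, pull-back to a smaller level is injective on $H^1_\m$, and push-forward is surjective on $H^2_\m$. By Poincar\'e duality, $H^1(Y_U,W_\F)_\m$ and $H^2(Y_U,W_\F)_\m$ are dual. We put
$$M(U)=H^2(Y_U,W)_\m=H_1^{\BM}(Y_U,W)_\m,$$
where $\BM$ denotes Borel--Moore homology. This $\CO$-module is finitely generated, and it is often finite.

\section{\bf Background on Siegel modular forms}\label{sec:siegel}

\subsection{Siegel modular forms}
Write $Z=\left(\begin{smallmatrix}\tau&z\\z&\tau'\end{smallmatrix}\right)$ for a point of the Siegel half plane $\mathfrak H_2$, and $e(t)=e^{2\pi it}$. Let $\mu(\gamma,Z)$ be the usual matrix-valued factor of automorphy. On functions $F(Z,u)$ which are homogeneous polynomials of degree $j$ in $u\in\C^2$, the action of weight $(k,2)$ is
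$$(F|\gamma)(Z,u)=\det\mu(\gamma,Z)^{-2}\,F\bigl(\gamma Z,\mu(\gamma,Z)^{-t}u\bigr).$$

Let $N\ge3$ be prime to $p$ and put $\cG=\Sp_4(\Z/N)$. Let $\mathcal A_N/\CO$ be the moduli scheme of principally polarised abelian surfaces with symplectic level $N$ structure. Let $\mathbb E$ be the Hodge bundle, $\omega=\det\mathbb E$ and $\mathcal E=\Sym^j\mathbb E\otimes\omega^2$. A \emph{Siegel modular form over $\F$} of weight $(k,2)$ and level $\Gamma(N)$ is a section $F$ of $\mathcal E\otimes\F$. For each $\gamma\in\cG$, the form $F|\gamma$ has an expansion
$$F_\gamma=\sum_{T\ge0}a_\gamma(T)\,e(\tr TZ),$$
and $F$ is a \emph{cusp form} if only definite $T$ occur. We use three facts from \cite[Chapters~IV and~V]{FC}. The scheme $\mathcal A_N$ is smooth with geometrically connected fibres. A form is determined by any one of its expansions. The bundle $\omega$ is ample on the minimal compactification.

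\subsection{Eigenforms and Galois representations}\label{sec:eigen}
For $\ell\nmid Np$ we put $T(\ell)F=\ell^{k-1}\sum_iF|\gamma_i$, where the $\gamma_i$ represent $\Gamma(N)\backslash\Gamma(N)\diag(1,1,\ell,\ell)\Gamma(N)$. This agrees with the normalisation of \cite{BDPS}.

Let $F$ be a cusp eigenform over $\F$. Its product with a large power of the Hasse invariant has the same eigenvalues. This product lifts to a cusp form of regular weight in characteristic zero, by ampleness and the relative vanishing theorem of \cite{Lan}. So by \cite{We} there is a semisimple $\bar r_F:G_\Q\to\GL_4(\overline\F_p)$ whose Frobenius polynomials are the spinor polynomials of $F$. In particular, $\tr\bar r_F(\Frob_\ell)$ is the eigenvalue of $T(\ell)$.

\subsection{Formal Siegel modular forms}
Put $m(A)=\diag(A,A^{-t})$ and $w=m\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The Jacobi group $\Gamma^J\subset\Sp_4(\Z)$ is generated by the translations, by $m\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, and by the copy of $\SL_2(\Z)$ acting on $\tau$.

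Fix any weight. For $m\ge0$, let $J_m$ be the $\CO$-module of families $(\psi_\gamma)_{\gamma\in\cG}$ of holomorphic functions on $\mathfrak H_2$ with two properties. First, $\psi_{\gamma\delta}=\psi_\gamma|\delta$ for $\delta\in\Gamma^J$. Second, the Fourier coefficients are defined over $\CO$ and are supported on the $T\ge0$ with lower right entry $m$. Spaces of Jacobi forms have finite dimension, so $J_m$ is finitely generated. It is saturated in the module of all expansions, so finitely many coefficients embed it as a direct summand of a free module.

A \emph{formal form} over an $\CO$-module $M$ is a family $(F_\gamma)_{\gamma\in\cG}$ of formal expansions with coefficients in $M$ such that:
\begin{itemize}
\item[(S)] $F_{\gamma w}=F_\gamma|w$ for all $\gamma$;
\item[(J)] for each $m$, the terms in which $T$ has lower right entry $m$ form an element of $J_m\otimes M$.
\end{itemize}
By the previous paragraph, it is then also a formal form over any submodule of $M$ that contains its coefficients.

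The following tool is a variant modulo $p$ of results of Aoki \cite{Ao}, Bruinier \cite{Br} and Bruinier--Raum \cite{BR}, and we adapt the arguments of the first two. See \cite{Fl} for related results over $\Z$.

\begin{prop}\label{prop:formal}
Every formal form of weight $(k,2)$ over $\F$ is a Siegel modular form over $\F$.
\end{prop}

\begin{proof}
We begin with $N=1$ and an even scalar weight $a$. We claim that a formal form is then a polynomial in Igusa's forms $E_4,E_6,\chi_{10},\chi_{12}$. By \cite[Theorem~9.3]{EZ}, an element of $J_m$ is $e(m\tau')\sum_{i=0}^mg_i\phi_{-2,1}^i\phi_{0,1}^{m-i}$, where $g_i$ is an elliptic modular form of weight $a+2i$. The constant terms in $\tau$ of $\phi_{-2,1}$ and $\phi_{0,1}$ are $X$ and $X+12$, where $X=e(z)-2+e(-z)$. The $X^i(X+12)^{m-i}$ are an $\CO$-basis of the polynomials of degree at most $m$, so the $g_i$ have coefficients in $\CO$.

Suppose that the first non-zero Fourier--Jacobi coefficient of our formal form has index $m$. By (S) it vanishes to order $m$ in $e(\tau)$, so each $g_i$ is divisible by $\Delta^m$ over $\F$. In particular $m\le a/10$. The first Fourier--Jacobi coefficients of $\chi_{10}$ and $\chi_{12}$ are $\Delta\phi_{-2,1}$ and $\Delta\phi_{0,1}$. So we can increase $m$ by subtracting a polynomial in the four forms, and the claim follows. The argument also shows that cusp forms of even weight lie in the ideal $(\chi_{10},\chi_{12})$. By ampleness, the two affine schemes $\mathcal A_N[1/\chi]$ with $\chi\in\{\chi_{10},\chi_{12}\}$ therefore cover the special fibre of $\mathcal A_N$.

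Now let $N\ge3$ and fix $\chi$. Let $B$ be the coordinate ring of $\mathcal A_N[1/\chi]\otimes\F$, a normal domain. Let $B'$ be the ring of weight zero quotients of scalar formal forms by powers of $\chi$. Elements of $B$ lift to $\CO$, so $B\subset B'$, and non-zero elements of $B$ are not zero divisors in $B'$. The group $\cG/\pm1$ acts on $B'$, and acts faithfully on $B$.

For $b'\in B'$, the coefficients of $\prod_{\gamma\in\cG}(X-\gamma b')$ come from formal forms of level one. (To check (J), lift the Fourier--Jacobi coefficients of the numerator of $b'$ to $\CO$.) So they lie in $B$. Thus $b'$ is integral over $B$, and $\sum_\gamma\gamma(b)\gamma(b')\in B$ for all $b\in B$. By the independence of automorphisms and Cramer's rule, $b'$ lies in the fraction field of $B$. Hence $B'=B$.

Finally, $\mathcal E$ is a projective module on $\mathcal A_N[1/\chi]$. So there are sections $F_i$ of $\mathcal E$ and $G_i$ of $\mathcal E^\vee$ with $\sum F_i\otimes G_i=\mathrm{id}$. A formal form $F$ of weight $(k,2)$ equals $\sum_i\langle G_i,F\rangle F_i$, and $\langle G_i,F\rangle\in B'=B$. The sections so obtained for $\chi_{10}$ and $\chi_{12}$ have the same expansions, so they glue.
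\end{proof}

\section{\bf Theta lifts of torsion Bianchi modular forms}\label{sec:lifting}

\begin{thm}\label{thm:main}
Let $p\ge7$ be split in $K$, let $k$ be even with $2\le k\le p+1$, and let $\gN$ be prime to $p$. Let $f$ be a Bianchi eigenclass modulo $p$ of weight $k$, level $\gN$ and trivial central character which satisfies {\rm(H)}. Then there is a Siegel cusp eigenform $F$ over $\overline\F_p$, of weight $(k,2)$ and trivial central character, such that
$$\bar r_F\simeq\Ind_K^\Q\rb_f.$$
It has level $\Gamma(N)$, where every prime factor of $N$ is auxiliary or divides $D\Nm(\gN)$.
\end{thm}

\begin{rem}\rm
We do not assume that $f$ lifts to characteristic zero at any level, and we impose no condition on $\rb_f$ at $p$. The proof uses Sweeting's converse theorem, recalled as Theorem~\ref{thm:sweeting}. At non-ordinary primes her theorem rests on work of Wan (see \cite{FW}).
\end{rem}

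The proof occupies the rest of this section and has four steps.
\begin{enumerate}
\item[(a)] The generating series of geodesics is a formal form over $M(U)$, and it is compatible with Hecke operators.
\item[(b)] If a cycle on a modular curve has non-zero image in $M(U)$, then the order of its image can be made arbitrarily large by shrinking $U$.
\item[(c)] By (b), it makes sense to say that $f$ detects a classical newform $g$. We find such a $g$ with $L(g,1)\ne0$.
\item[(d)] The geodesic from $0$ to $\infty$ then gives a non-zero Fourier coefficient of the series.
\end{enumerate}

\subsection{The theta series}\label{sec:theta}
Let $V$ be the space of $2\times2$ Hermitian matrices over $K$, with quadratic form $Q=-\det$ and bilinear form $(x,y)=Q(x+y)-Q(x)-Q(y)$. Let $G=\mathrm{GSO}(V)$, with similitude character $\nu$. Then $G/\mathbb G_m=\mathrm{Res}_{K/\Q}\PGL_2$, and $\HH$ is the space of negative lines in $V_{\mathbb R}$. For a level $U$, let $\tilde U$ be the maximal compact subgroup of its preimage in $G(\A^f)$, so that $Y_U=G(\Q)\backslash\HH\times G(\A^f)/\tilde U$.

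Choose a $\tilde U$-stable even lattice $L\subset V$ and a multiple $N$ of its level, prime to $p$, such that $\tilde U_\ell$ is the full stabiliser of $L_\ell$ for $\ell\nmid N$. We identify $W$ with the quotient of $\Sym^j(L\otimes\CO)$ by the multiples of the invariant quadratic tensor, the action being twisted by $\nu^{-j/2}$. Let $\varphi:(L^\vee/L)^2\to\CO$ be a $\tilde U$-invariant function, viewed as a function on $V(\A^f)^2$.

A pair $\x=(x_1,x_2)$ whose Gram matrix $Q(\x)$ is positive definite determines a geodesic $\HH_\x$, consisting of the lines orthogonal to $\x$. The normal frame $\x$ orients it. For $h\in G(\A^f)$, let $t_h$ be the positive rational number with $t_h\nu(h)\in\widehat\Z^\times$. We define
$$\Theta_\varphi=\sum_{(\x,h)}\varphi(h^{-1}\x)\,\bigl[(\HH_\x\times h)\otimes t_h^{j/2}(\x u)^j\bigr]\,e\bigl(t_h\tr Q(\x)Z\bigr).$$
The sum is over $G(\Q)$-orbits, with $Q(\x)>0$ and $h\in G(\A^f)/\tilde U$. Each geodesic is taken modulo its stabiliser, and its class is taken in $M(U)$.

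\begin{lem}\label{lem:theta}
The series $\Theta_\varphi$ is the expansion at $\gamma=1$ of a formal form of weight $(k,2)$ over $M(U)$, all of whose expansions involve only definite $T$.
\end{lem}

\begin{proof}
We use the device of Zhang \cite{Zh1}, which computes each Fourier--Jacobi coefficient on a cycle of codimension one. We may treat the components of $Y_U$ separately. After replacing $(L,Q)$ by $(hL,t_hQ)$, we have to consider
$$\theta_\varphi=\sum_{\x\in\Gamma\backslash(L^\vee)^2}\varphi(\x)\,[\HH_\x\otimes(\x u)^j]\,e(\tr Q(\x)Z),$$
where $\Gamma$ is the fundamental group of the component. Let $\varphi\mapsto\varphi|\gamma$ be the Weil representation. It factors through $\cG$, is defined over $\CO$, commutes with $\Gamma$, and satisfies
\begin{equation}\label{eq:weil}
(\varphi|m(A))(\x)=\chi_K(\det A)\,\varphi(\x A^{-1}),\qquad A\in\GL_2(\Z/N).
\end{equation}
We show that $(\theta_{\varphi|\gamma})_\gamma$ is a formal form. For $\delta$ in the Siegel parabolic subgroup of $\Sp_4(\Z)$, the identity $\theta_{\varphi|\delta}=\theta_\varphi|\delta$ holds term by term, the sign $\chi_K(-1)=-1$ accounting for the orientation. This gives (S).

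The part of $\theta_\varphi$ of index $m>0$ is a finite sum over the orbits of vectors $x=x_2$ with $Q(x)=m$. The term of $x$ is the image of a series $\Psi_x(\varphi)$ with coefficients in
$$H_1^{\BM}(\Gamma_x\backslash\HH_x,W)=H^1(\Gamma_x,W),$$
where $\HH_x$ is the plane orthogonal to $x$. This module is torsion-free. Indeed, $L_p\simeq M_2(\Z_p)$, and after scaling we may assume that $x=\diag(1,b)$. By strong approximation, the reduction of $\Gamma_x$ contains a diagonal $\SL_2(\F_p)$ if $p\nmid b$, and a Sylow $p$-subgroup of $\SL_2(\F_p)^2$ if $p\mid b$. As $j<p$, in both cases $H^0(\Gamma_x,W_\F)$ is spanned by $x^j$, which lifts to an invariant of $W$. So (J) follows if we prove $\Psi_x(\varphi|\delta)=\Psi_x(\varphi)|\delta$ over $\C$, for $\delta\in\SL_2(\Z)$.

Represent the points of $\HH_x$ by vectors with $Q=-1$ in one half-cone, and fix a generic point $c$. Pair $\Psi_x(\varphi)$ with a cycle $\sum_i[c,\gamma_ic]\otimes P_i$. Here $\gamma_i\in\Gamma_x$, the $P_i$ are harmonic polynomials of degree $j$ on $V$, and $\sum_i(\gamma_i^{-1}P_i-P_i)=0$. Up to the factor $\pm\frac12e(m\tau')$, the result is
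\begin{equation}\label{eq:sgn}
\sum_i\sum_{y\in L^\vee}\varphi(y,x)\bigl(\mathrm{sgn}(y,\gamma_ic)-\mathrm{sgn}(y,c)\bigr)P_i(u_1y+u_2x)\,e\bigl(Q(y)\tau+(x,y)z\bigr).
\end{equation}

Put $\mathrm E(t)=2\int_0^te^{-\pi s^2}ds$. For $\mathfrak z\in V_\C$ put $v=\mathrm{Im}\,\tau$ and $y^*=\sqrt v\,(y+\mathrm{Im}\,\mathfrak z/v)$. Zwegers \cite[Chapter~2]{Zw} proves that the series \eqref{eq:sgn} converges, and that
$$\vartheta(\tau,\mathfrak z)=\sum_y\varphi(y,x)\bigl(\mathrm E((y^*,c'))-\mathrm E((y^*,c))\bigr)e\bigl(Q(y)\tau+(y,\mathfrak z)\bigr)$$
transforms as a Jacobi form of weight $2$ and index $Q$ for the Weil representation. Let $\xi\in V_\C$ be isotropic. Then $Q(zx+u_1\xi)=mz^2+zu_1(x,\xi)$. Hence
$$\vartheta(\tau,zx+u_1\xi)\,e\bigl(m\tau'+u_2(x,\xi)\bigr)$$
obeys the required law in $(Z,u)$ under $\SL_2(\Z)$, and so does its holomorphic Taylor coefficient of degree $j$ in $u$. That coefficient is linear in $(\,\cdot\,,\xi)^j$, and such polynomials span the harmonic ones.

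We thus get a completion of \eqref{eq:sgn} which obeys the required law. The two series differ by $\sum_i\bigl(R(\gamma_ic,P_i)-R(c,P_i)\bigr)$, where $R(c,P)$ is formed with $\mathrm E((y^*,c))-\mathrm{sgn}(y,c)$. The series $R(c,P)$ converges absolutely, because $Q(y)+(y,c)^2/2$ is positive definite. Since $R(\gamma c,P)=R(c,\gamma^{-1}P)$ for $\gamma\in\Gamma_x$, the difference is zero.
\end{proof}

\begin{lem}\label{lem:hecke}
For $\ell\nmid Np$ we have $T(\ell)\Theta_\varphi=\sum_{\Nm(\mathfrak l)=\ell}T_{\mathfrak l}\,\Theta_\varphi$ as formal expansions.
\end{lem}

\begin{proof}
This is Eichler's commutation relation. Take representatives $\gamma_i=\sigma_A\left(\begin{smallmatrix}A&NB\\0&\ell A^{-t}\end{smallmatrix}\right)$, with $\sigma_A\in\Sp_4(\Z)$ congruent to $m(A^{-1})$ modulo $N$. The matrix $A=1$ occurs with $\ell^3$ values of $B$. There are $\ell+1$ matrices of determinant $\ell$, each occurring with $\ell$ values of $B$, and $A=\ell$ occurs once.

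Substitute $\y=\x A$ and use \eqref{eq:weil}. We get the series which defines $\Theta_\varphi$, with $Z$ replaced by $Z/\ell$ and with a new function in place of the characteristic function of $L_\ell^2$. This function is supported on the $\y\in L_\ell^2$ which span a totally isotropic subspace of $L/\ell L$. According as the subspace has dimension $2$, $1$ or $0$, its value is
$$1,\qquad 1+\chi_K(\ell),\qquad 1+\chi_K(\ell)(\ell+1)+\ell.$$
If $\ell$ is inert, dimension $2$ is impossible and the function vanishes. If $\ell$ splits, the function counts the totally isotropic planes of $L/\ell L$ which contain $\y$. The preimages of these planes are the lattices $h'L$, where $h'$ runs over the cosets in the double cosets of similitude $\ell$ defining $T_{\mathfrak l}$ and $T_{\bar{\mathfrak l}}$. Since $t_{hh'}=t_h/\ell$, the lemma follows.
\end{proof}

\subsection{Raising the order of a cycle}
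Let $x_0=\left(\begin{smallmatrix}0&\sqrt D\\-\sqrt D&0\end{smallmatrix}\right)$. Its stabiliser in $\mathrm{SO}(V)$ is $G_0=\PGL_{2/\Q}$. For a compact open subgroup $\cK\subset G_0(\A^f)$ with $\cK_p=G_0(\Z_p)$, put
$$X_\cK=G_0(\Q)\backslash\HH_{x_0}\times G_0(\A^f)/\cK.$$
This is the quotient of a modular curve by complex conjugation. If $\cK\subset U$, then pushing $c\otimes x_0^j$ forward defines a map
$$\iota_U:H_1^{\BM}(X_\cK,\CO)\to M(U).$$
We write $c|_{\cK'}$ for the pull-back of $c$ to a smaller level $\cK'$.

\begin{prop}\label{prop:order}
Suppose that $\iota_U(c)\ne0$, and let $e\ge0$. Then there are $U'\subset U$ and $\cK'\subset\cK\cap U'$, differing from $U$ and $\cK$ only at auxiliary primes, such that $p^e\iota_{U'}(c|_{\cK'})\ne0$.
\end{prop}

We need the following consequence of \cite[Theorems~2.3.7 and~3.1.1]{ACC}. (These concern $\GL_2$, and apply to $M(U)$ because push-forward is surjective.) Let $\T$ be the Hecke algebra of $M(U)/\varpi$. There is an ideal $\mathfrak j$ with $\mathfrak j^\delta=0$, where $\delta$ is independent of $U$, and a lift $\rho:G_K\to\GL_2(\T/\mathfrak j)$ of $\rb$ with the usual Frobenius polynomials. Suppose that $q\ne p$ is split and that $U_q$ lies between an Iwahori subgroup and its pro-$q$ radical. Then for $v\mid q$ we may include in $\T$ the operators $t_{v,1}(a),t_{v,2}(a)$, $a\in K_v^\times$, which come from the diagonal torus. Suitably normalised, the characters $t_{v,1},t_{v,2}$ give the characteristic polynomials of $\rho$ on the Weil group at $v$.

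We also need a restriction on $\rho$ at $p$. For a place $v$, let $R_v$ be the universal lifting ring of $\rb|_{G_v}$ over $\F$, with determinant $\bar\epsilon^{k-1}$. If $v\nmid p$, then $\dim R_v=3$ by \cite[Theorem~2.5]{Sh}. Let $\wp$ and $\bar\wp$ be the places above $p$.

\begin{lem}\label{lem:atp}
There is a quotient $R_p$ of $R_\wp\widehat\otimes R_{\bar\wp}$, of dimension at most $8$ and independent of $U$, through which the restrictions of $\rho$ to $G_\wp$ and $G_{\bar\wp}$ factor.
\end{lem}

\begin{proof}
As in \cite[Section~4]{ACC}, we move to the middle degree of a Shimura variety. Choose $n$, exactly divisible by $p$, such that the manifold $Y(n)$ of principal level $n$ for $\GL_{2/K}$ is neat and covers $Y_U$. Let $\tilde X$ be the locally symmetric space of principal level $n$ for the quasi-split group $\mathrm U(2,2)$. Let $\mathcal V$ be the local system given by its standard representation. Let $\tilde\m$ be the pull-back of $\m$ under the Satake map for the Siegel parabolic. Its Galois representation is $\rb(a)\oplus\rb^c(b)$, for certain fixed Tate twists. An auxiliary prime $q\equiv1\bmod p$ shows that this is decomposed generic. We use three known facts.
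\begin{enumerate}
\item[(i)] The module $H^4(\tilde X,\mathcal V)_{\tilde\m}$ is torsion-free and surjects onto $H^4(\partial\tilde X,\mathcal V)_{\tilde\m}$. This follows from the vanishing theorem of Caraiani and Scholze \cite{CS}, in the form proved for all CM fields by Koshikawa \cite[Theorem~1.3]{Ko}.
\item[(ii)] The cohomology $H^*(\partial\tilde X,\mathcal V)_{\tilde\m}$ is that of the Siegel stratum \cite[Theorem~2.4.2]{ACC}. So it has as a direct summand the localised cohomology of a bundle of $4$-tori over $Y(n)$.
\item[(iii)] The Hecke module $H^4(\tilde X,\mathcal V)_{\tilde\m}[1/p]$ is semisimple and cuspidal \cite[Theorem~2.4.11]{ACC}. That theorem requires that no Kostant constituent of $\mathcal V$ be the weight of a Bianchi cusp form. This holds because the Hodge--Tate weights $\{0,1,2,4\}$ cannot be split into two pairs with the same difference.
\end{enumerate}

By Section~\ref{sec:homology}, the localised Leray spectral sequence of the torus bundle lies in columns $1$ and $2$, so it degenerates. The degree $2$ cohomology of the fibre is non-zero by Kostant's theorem. The level at $p$ is a pro-$p$ group, so this cohomology has the constant quotient $\F$, and $W_\F$ is constant on $Y(n)$. By right exactness, the action of the unitary Hecke algebra on $H^2(Y(n),\F)_\m$, and hence on $M(U)/\varpi$, factors through the Hecke algebra $A$ of $H^4(\tilde X,\mathcal V)_{\tilde\m}$. By (i) and (iii), $A$ is reduced and $\CO$-flat. By \cite[Theorem~2.3.3]{ACC}, each point of $A[1/p]$ carries a semisimple $4$-dimensional Galois representation which is potentially semistable at $\wp$, with fixed Hodge--Tate weights and tame type. Only finitely many types are possible.

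By \cite[Theorem~1.4.4 and Proposition~1.5.1]{BC}, these representations combine into one with values in $\left(\begin{smallmatrix}M_2(A)&M_2(\mathfrak b)\\M_2(\mathfrak c)&M_2(A)\end{smallmatrix}\right)$. Here $\mathfrak b$ and $\mathfrak c$ are fractional ideals, and the reducibility ideal $\mathfrak{bc}$ maps to zero in $\T/\mathfrak j$. Conjugation by $\diag(X,X,1,1)$ gives a representation over the reduced flat ring $A[\mathfrak bX,\mathfrak cX^{-1}]$. Its points in characteristic zero are conjugate to the representations above, and it specialises to $\rho(a)\oplus\rho^c(b)$. So the restriction of $\rho(a)\oplus\rho^c(b)$ to $G_\wp$ is a point of the union of finitely many of Kisin's potentially semistable lifting spaces. Let $R_p$ be the quotient defined by this condition.

To bound its dimension we use the stacks $\cX_d$ of Emerton and Gee for $\Q_p$ \cite{EG}. They have affine diagonal of finite presentation, the lifting rings are versal to them, and $\dim\cX_{2,\mathrm{red}}=1$. Kisin's rings are versal to closed substacks whose special fibres are algebraic of finite type \cite[Section~4.8]{EG}. The direct sum map $\cX_2\times\cX_2\to\cX_4$ is representable and of finite presentation, since its fibres parametrise involutions of trace zero. So the preimage of each of those special fibres is algebraic of finite type, and its reduced substack lies in $\cX_{2,\mathrm{red}}\times\cX_{2,\mathrm{red}}$. The quotient of a lifting ring cut out by $\cX_{2,\mathrm{red}}$ has dimension $1+\dim\GL_2=5$. It is stable under unramified twists, so fixing the determinant leaves dimension at most $4$. Hence $\dim R_p\le8$.
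\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:order}]
We use the patching method of Calegari and Geraghty \cite{CG}. The levels at $\q$ and $\bar\q$ will be tied together, so that the modular curve lifts to the Taylor--Wiles covers.

\smallskip\noindent\emph{Choice of primes.}
Let $S$ be the set of places above $pD\Nm(\gN)$ and above the primes where $U$ or $\cK$ is not the standard maximal subgroup. Put $\mathcal H=H^1(G_{K,S},\ad^0\rb(1))$ and $r=\max(3,\dim\mathcal H)$. We claim that for each $n$ there is a set $\mathcal Q_n$ of $r$ auxiliary primes $q\equiv1\bmod p^n$, outside $S$, such that the restriction of $\mathcal H$ to the primes $\q$ is injective and its restriction to the primes $\bar\q$ is zero.

Let $0\ne\kappa\in\mathcal H$. Let $K_1$ be the field cut out by $\rb$, $\rb^c$ and $\zeta_{p^n}$. Let $K_2/K_1$ be cut out by the $c$-conjugates of all classes in $\mathcal H$. As $H^i(\SL_2(\F_0),\ad^0)=0$ for $i\le1$, the class $\kappa$ is non-zero on $G_{K_1}$. It is still non-zero on $G_{K_2}$, because the first factor $\SL_2(\F_0)$ acts trivially on $\mathrm{Gal}(K_2/K_1)$. So $\kappa(G_{K_2})$ spans $\ad^0\rb(1)$. Choose $\sigma\in G_{K(\zeta_{p^n})}$ with image $(g_0,g_0^2)$. After raising $\sigma$ to a large power of $p^2$, all the classes considered vanish on the group it generates. Choose $\tau\in G_{K_2}$ with $\kappa(\tau)\notin(\sigma-1)\ad^0\rb(1)$. If $\Frob_\q=\tau\sigma$, then $\kappa$ is non-zero at $\q$ and $\mathcal H$ vanishes at $\bar\q$. The claim follows.

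\smallskip\noindent\emph{The modules.}
Let $U_{0,n}\subset U$ be given by Iwahori level at all places above $\mathcal Q_n$. Put $\Delta_n=\prod_{q\in\mathcal Q_n}\F_q^\times\otimes\Z/p^n$. The ratio of the diagonal entries at $\q$, divided by the same ratio at $\bar\q$, defines a surjection $U_{0,n}\to\Delta_n$. Let $U_n$ be its kernel. Then $\cK_n=\cK\cap U_{0,n}$ is contained in $U_n$. Put $M_n=M(U_n)$ and $c_n=\iota_{U_n}(c|_{\cK_n})$. The image of $c_n$ in $M(U)$ is $\prod_q(q+1)\,\iota_U(c)$, a unit multiple of $\iota_U(c)$.

As $q\equiv1\bmod p$, the Iwahori Hecke algebra over $\F$ at $v\mid q$ is the group algebra of the extended affine Weyl group. Its translation part has two generalised eigenspaces on $M(U_{0,n})/\varpi$, given by the two orderings of the eigenvalues of $\rb(\Frob_v)$. The finite Weyl group exchanges them, and its invariants are the spherical vectors. So $d=\dim M(U_{0,n})/\varpi=4^r\dim M(U)/\varpi$ is independent of $n$. By Section~\ref{sec:homology}, a minimal complex of $\CO[\Delta_n]$-modules computing $H^*(Y_{U_n},W)_\m$ has rank $d$ in degrees $1$ and $2$ and is zero elsewhere. Write $\CO[\Delta_n]$ as a quotient of $\Lambda=\CO[[y_1,\dots,y_r]]$ in the usual way, and put $I=(y_1,\dots,y_r)$. Then $M_n$ is the cokernel on $\CO[\Delta_n]^d$ of a matrix $A_n\in M_d(\Lambda)$.

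\smallskip\noindent\emph{The Hecke algebras.}
Let $\T_n$ be the Hecke algebra of $M_n/\varpi$, including the operators $t_{v,i}$ above $\mathcal Q_n$, and put $B_n=\T_n/\mathfrak j$. We claim that there is a constant $C$, independent of $n$ and $s$, with
\begin{equation}\label{eq:growth}
\dim_\F B_n/I^sB_n\le Cs^{r-1}.
\end{equation}
There are at most $d$ local factors of $B_n$; let $B$ be one of them. Over $B$ we have $\rho|_{G_v}=t_{v,1}\oplus t_{v,2}$ for $v\mid q$. By the definition of $U_n$, the character $t_{\q,1}t_{\bar\q,1}$ of $\Q_q^\times$ is unramified. So $B$ is a quotient of the ring $R$ which classifies deformations over $\F$ with fixed determinant, unramified outside $S$ and $\mathcal Q_n$, satisfying this condition and that of Lemma~\ref{lem:atp}.

The condition at $q$ is a hyperplane in the $4$-dimensional space $H^1(K_\q,\ad^0\rb)\oplus H^1(K_{\bar\q},\ad^0\rb)$. Its annihilator is a line of unramified classes which projects injectively to each factor. By the choice of $\mathcal Q_n$, the dual Selmer group is therefore zero. Add $\PGL_2$-framings at $S$. In the Greenberg--Wiles formula each $q$ contributes $3-2=1$ and the complex place contributes $-3$. So $R[[w_1,\dots,w_{3|S|}]]$ is topologically generated by $r-3$ elements over $R_p\widehat\otimes\widehat\bigotimes_{v\in S,\,v\nmid p}R_v$. It is thus a quotient of a fixed ring of dimension at most
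$$8+3(|S|-2)+r-3=3|S|+r-1.$$
Comparing Hilbert--Samuel functions gives $\dim_\F R/\m_R^s=O(s^{r-1})$, uniformly in $n$. The module $M_n$ has $d$ generators over $\Lambda$, so the Cayley--Hamilton theorem gives $t^d\in IB$ for all $t\in\m_B$. As $\m_B$ has a bounded number of generators, a bounded power of it lies in $IB$. This proves \eqref{eq:growth}.

\smallskip\noindent\emph{The limit.}
Lift $c_n$ to $v_n\in\Lambda^d$. After passing to a subsequence, $A_n\to A$ and $v_n\to v$. Choose $a$ with $\iota_U(c)\notin\varpi^aM(U)$. Then $v_n\notin A_n\Lambda^d+(\varpi^a,I)\Lambda^d$ for all $n$, so $v\notin A\Lambda^d$.

Suppose that $\det A\equiv0\bmod\varpi$. Then $bA=0$ for some non-zero row vector $b$ over $\Lambda/\varpi$. Let $s_0$ be its $I$-adic order. For fixed $s$ and large $n$, an element of $\Lambda/\varpi$ which kills $M_n/(\varpi,I^s)$ must have order at least $s-s_0$. On the other hand, if $s$ is large, \eqref{eq:growth} provides a non-zero $P\in\F[y_1,\dots,y_r]$ of degree at most $s/2\delta$ whose image lies in $I^sB_n$. Then $P^\delta\in I^s\T_n$ kills $M_n/(\varpi,I^s)$ and has order at most $s/2$. This is a contradiction.

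So $\Lambda^d/A\Lambda^d$ has no $\varpi$-torsion, and $p^ev\notin A\Lambda^d$. This remains true modulo some power of the maximal ideal of $\Lambda$. Hence $p^ec_n\ne0$ for large $n$.
\end{proof}

\subsection{Visible newforms}
Call a level $U$ \emph{admissible} if $U_\ell$ is a $G_0(\Q_\ell)$-conjugate of $\PGL_2(\CO_K\otimes\Z_\ell)$ for every $\ell\nmid D\Nm(\gN)$ which is not auxiliary. Put $\mathcal C=\varinjlim_\cK H_1^{\BM}(X_\cK,\CO)$, the limit being taken under pull-back. A class $c\in\mathcal C$ is \emph{visible} if $\iota_U(c|_\cK)\ne0$ for some admissible $U$ and some $\cK\subset U$ at which $c$ is defined.

By Proposition~\ref{prop:order}, every non-zero multiple of a visible class is visible. Let $\cK''$ be an open normal subgroup of $\cK$. Pulling back from $\cK'$ to $\cK'\cap\cK''$ multiplies $\iota_{U'}$ by a divisor of $[\cK:\cK'']$. So the proposition also shows that visibility can be witnessed at arbitrarily small levels. Hence the invisible classes form a saturated $G_0(\A^{f,p})$-submodule of $\mathcal C$, and visibility makes sense in $\mathcal C\otimes\overline\Q_p$.

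By the theorems of Eichler--Shimura and Manin--Drinfeld, $\mathcal C\otimes\overline\Q_p$ is the direct sum of an Eisenstein part and of pairwise non-isomorphic irreducible representations $\sigma_g$. Here $g$ runs over the newforms of weight $2$, trivial character and level $N_g$ prime to $p$. We call $g$ \emph{visible} if $\sigma_g$ contains a visible class. In that case, every class with non-zero component in $\sigma_g$ is visible. Let $\cT_g$ be a lattice in the $p$-adic Galois representation of $g$, with cyclotomic determinant.

\begin{lem}\label{lem:seed}
There is a visible newform $g$ such that the image of $G_\Q$ on $\cT_g/\varpi$ contains a conjugate of $\SL_2(\F_p)$, and such that inertia at some auxiliary prime $s$ acts on $\cT_g/\varpi$ by non-scalar matrices.
\end{lem}

\begin{proof}
We use a good dihedral prime in the manner of Khare and Wintenberger \cite{KW}, and a generation argument for modular symbols in the spirit of Ash and Stevens \cite{AS}.

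Fix an auxiliary prime $\ell_0$, and pull $f$ back to principal level at $\ell_0$, which gives an admissible level. Let $S_0$ be the set of primes dividing $2p\ell_0D\Nm(\gN)$. Choose a prime $t>5$ outside $S_0$ with $t\equiv1\bmod4$. By Lemma~\ref{lem:aux}(b), there is an auxiliary prime $s$ with $s\equiv4\bmod p$ and $s\equiv-1\bmod t$ which splits in every quadratic field unramified outside $S_0$. Note that $p\nmid|\PGL_2(\F_s)|$.

For $v\mid s$, the translate of $f$ by $\diag(\varpi_v,1)$ has a non-zero component in the Steinberg representation $\mathrm{St}$ of $\PGL_2(\F_s)$. For otherwise the translate would be spherical, and the eigenvalues of $\rb(\Frob_v)$ would have ratio $s$. Applying this at both places in turn, we find $\mathrm{St}\boxtimes\mathrm{St}$ in the span of the translates of $f$. Let $\kappa_s$ be a cuspidal representation of $\PGL_2(\F_s)$ attached to a character of order $t$. The character table shows that $\kappa_s$ occurs in $\mathrm{St}\otimes\mathrm{St}$. So there is a non-zero class $\phi$, with the eigenvalues of $f$, which is $\kappa_s$-isotypic under $G_0(\Z_s)$.

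Every ray class of $K$ contains primes $\q$ with $a_\q\ne0$. So $\phi$ is non-zero on every connected component, at every smaller level. Hence it does not vanish on any congruence subgroup of $\SL_2(K)$. The translates of $x_0^j$ span $W_\F$, so the same is true of the homomorphism
$$\gamma\mapsto\phi\bigl(\{\infty,\gamma\infty\}\otimes x_0^j\bigr),$$
which is defined on any sufficiently small congruence subgroup.

We claim that $(h\phi)(\{0,\infty\}\otimes x_0^j)\ne0$ for some $h\in\SL_2(K\otimes\Q_{\ell_0})$. Call two cusps $\alpha,\beta$ equivalent if $(h\phi)(\{\alpha,\beta\}\otimes x_0^j)=0$ for all $h$. This relation is preserved by a principal congruence subgroup $\Gamma'$ of $\SL_2(\CO_K[1/\ell_0])$. If $0$ and $\infty$ are equivalent, the stabiliser of their class contains the upper and lower unipotent subgroups of $\Gamma'$. These generate a subgroup of finite index, by Vaserstein's theorem \cite{Li}. By Serre \cite{Se}, the congruence kernel of $\Gamma'$ is the group of roots of unity of $K$, whose order is prime to $p$. So the homomorphism above vanishes on a congruence subgroup. This contradiction proves the claim.

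Thus the $\kappa_s$-component of $\{0,\infty\}$ is visible. This gives a visible newform $g$, unramified outside $S_0\cup\{s\}$ and supercuspidal of type $\kappa_s$ at $s$. The restriction of $\cT_g/\varpi$ to $G_s$ is irreducible, with inertia of projective order $t$. As $t>5$, the projective image of $G_\Q$ is not $A_4$, $S_4$ or $A_5$. If $\cT_g/\varpi$ were induced from a quadratic field, that field would be unramified outside $S_0$, since $t$ is odd. Then $s$ would split in it, contrary to the irreducibility on $G_s$. Dickson's theorem finishes the proof.
\end{proof}

Let $\Sel(g)\subset H^1(\Q,\cT_g\otimes E/\CO)$ consist of the classes which are unramified outside $pN_g$ and finite flat at $p$. Let $r(g)$ be its corank. We now lower $r(g)$ by raising the level. This idea is due to Bertolini and Darmon \cite{BD} and was developed in \cite{Zh2,Sw}. What we must add is that visibility can be preserved.

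\begin{lem}\label{lem:raise}
Let $g$ be as in Lemma~\ref{lem:seed}. Put $(r',\varepsilon)=(r(g)-1,1)$ if $r(g)>0$, and $(r',\varepsilon)=(0,-1)$ otherwise. Then there is a visible newform $g'$ with the same residual representation such that $r(g')\le r'$ and $a_q(g')=\varepsilon$ for some prime $q$ exactly dividing $N_{g'}$.
\end{lem}

\begin{proof}
Write $\cT=\cT_g$. Let $C_0$ be the length of $\Sel(g)$ modulo its divisible part. For $\ell\mid N_g$ the group $H^1(\Q_\ell,\cT)$ is finite, by purity. Let $\varpi^{C_1}$ kill these groups, and put $C=C_0+C_1$. Let $c$ be a $g$-eigenclass of level $\Gamma_0(N_g)$ which is not divisible by $\varpi$. Since $\varpi^Cc$ is visible, we can choose $U$, $\cK$ and then $n>C$ such that
\begin{equation}\label{eq:vis}
\varpi^C\iota_U(c|_\cK)\notin\varpi^nM(U).
\end{equation}
If $r(g)>0$, choose $\kappa\in H^1(\Q,\cT)$ in the Tate module of $\Sel(g)$, with non-zero reduction $\bar\kappa$.

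\smallskip\noindent\emph{Choice of $q$.}
Some product of squares $\gamma\in G_K$ acts on $\cT/\varpi$ as $\varepsilon\diag(1,4)$: take the square of an element with $\bar\epsilon=2$ and adjust it by commutators. After raising $\gamma$ to a power of $p$, it has order prime to $p$ on $\cT/\varpi^n$. The image of $G_K$ on $\cT/\varpi^n$ contains $-1$, so $\bar\kappa$ is non-zero on the kernel of this action, and its values there span $\cT/\varpi$. Multiplying $\gamma$ by a square in this kernel, we may assume, when $r(g)>0$, that $\bar\kappa(\gamma)\notin(\gamma-1)\cT/\varpi$.

Let $K'/K$ be cut out by $\cT/\varpi^n$ and $\bar\kappa$. Its maximal subextension unramified at $s$ is solvable, so Lemma~\ref{lem:aux}(b) applies. We get an auxiliary prime $q\equiv4\bmod p$, not involved in $N_g$, $U$ or $\cK$, such that
$$a_q(g)\equiv\varepsilon(q+1)\bmod\varpi^n.$$
If $r(g)>0$, then $\kappa$ generates $H^1_{\mathrm{ur}}(\Q_q,\cT/\varpi^n)\simeq\CO/\varpi^n$.

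\smallskip\noindent\emph{The new cycle.}
Let $\pi_1,\pi_2$ be the degeneracy maps from level $N_gq$ to level $N_g$, where $\pi_2$ is translation by a diagonal matrix $\eta\in G_0(\Q_q)$. Put $c'=\pi_1^*c-\varepsilon\pi_2^*c$. Both $\pi_{1*}c'$ and $\pi_{2*}c'$ are divisible by $\varpi^n$. Localise at the maximal ideal of $g$. By Ihara's lemma \cite{Ri}, $(\pi_{1*},\pi_{2*})$ is surjective and $c'$ is not divisible by $\varpi$. So $c'$ is congruent modulo $\varpi^n$ to a $q$-new class $\tilde c$. We may take $\tilde c$ in the Atkin--Lehner eigenspace of $c'$, where $a_q=\varepsilon$. Let $\T'$ be the local Hecke algebra, away from $pqN_g$, of this part of the new lattice. Its action on $\tilde c$ defines a map $\T'\to\CO/\varpi^n$ given by the eigenvalues of $g$.

The level $U'=\eta_\q U\eta_\q^{-1}$ is admissible and contains $\cK\cap\Gamma_0(q)$. Identify $M(U')$ with $M(U)$ by translation. Then $\iota_{U'}\pi_1^*$ and $\iota_{U'}\pi_2^*$ are $\iota_U$ followed by the double cosets of $\eta_\q$ and of $\eta^{-1}\eta_\q=\eta_{\bar\q}^{-1}$. Hence
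\begin{equation}\label{eq:euler}
\iota_{U'}(c')=q^{-j/2}(T_\q-\varepsilon T_{\bar\q})\,\iota_U(c).
\end{equation}
By Lemma~\ref{lem:aux}(a), the operator on the right is invertible on $M(U)$.

\smallskip\noindent\emph{The Selmer module.}
By Carayol's theorem there is a Galois representation $\cT'$, free of rank $2$ over $\T'$, which specialises to $\cT/\varpi^n$. At $q$ it is an extension of the unramified character $\Frob_q\mapsto\varepsilon$ by its Tate twist. For a discrete $\T'$-module $P$, let $\Sel'(P)\subset H^1(\Q,\cT'\otimes P)$ consist of the classes which are unramified outside $pqN_g$, finite flat at $p$, and zero in the cohomology of the unramified quotient at $q$. The module $\cT/\varpi$ has no invariants, and both local conditions can be tested in any larger module. So $\Sel'(P[\mathfrak a])=\Sel'(P)[\mathfrak a]$ for all ideals $\mathfrak a$. Let $X$ be the Pontryagin dual of $\Sel'(\T'^\vee)$. Then $X\otimes\CO/\varpi^n$ is dual to $\Sel'(\CO/\varpi^n)$. Moreover $X$ has rank $r(g')$ at the point of $\T'$ given by a newform $g'$, since the local cohomology at $q$ is finite.

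We claim that $\Sel'(\CO/\varpi^n)$ has length at most $C$ modulo a submodule with $r'$ generators. If $\varepsilon=-1$, then $H^1(\Q_q,\cT/\varpi^n)=0$, so this group is $\Sel(g)[\varpi^n]$ and the claim is clear. Let $\varepsilon=1$. Then $H^1(\Q_q,\cT/\varpi^n)$ is the sum of the unramified line and the line defining $\Sel'$, and these two lines pair perfectly. Let $\kappa'\in\Sel'(\CO/\varpi^n)$. The local pairings of $\kappa'$ with $\varpi^{C_1}\kappa$ vanish away from $q$; at $p$ this is because flat classes are orthogonal. By global reciprocity, $\varpi^{C_1}\kappa'$ is zero at $q$. So the classes which vanish at $q$ have colength at most $C_1$. They form a complement to the span of $\kappa$ in $\Sel(g)[\varpi^n]$. This complement is the sum of $(\CO/\varpi^n)^{r'}$ and a module of length at most $C_0$, which proves the claim.

Fitting ideals commute with base change, so there is $t\in\mathrm{Fitt}_{r'}(X)$ which maps to $\varpi^C$ in $\CO/\varpi^n$. Then $t\tilde c\equiv\varpi^Cc'\bmod\varpi^n$. By \eqref{eq:vis} and \eqref{eq:euler}, $t\tilde c$ is visible. So some newform $g'$ at which $t$ does not vanish is visible, and such a form has $r(g')\le r'$.
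\end{proof}

We use the following special case of \cite[Corollary~C]{Sw}.

\begin{thm}[Sweeting]\label{thm:sweeting}
Let $g$ be a non-CM newform of weight $2$, trivial character and level prime to $p$, with $\cT_g/\varpi$ absolutely irreducible. Suppose that $a_q(g)=-1$ for some prime $q$ exactly dividing $N_g$. Let $K'$ be an imaginary quadratic field in which all primes dividing $pN_g$ split. If the Selmer group of $\cT_g$ over $K'$ has rank one, then $L'(g/K',1)\ne0$.
\end{thm}

\begin{prop}\label{prop:Lvalue}
There is a visible newform $g$ with $L(g,1)\ne0$.
\end{prop}

\begin{proof}
Start from Lemma~\ref{lem:seed}. Apply Lemma~\ref{lem:raise} until the corank is zero, and then once more. We get a visible $g$ with finite Selmer group over $\Q$ which satisfies the conditions on $g$ in Theorem~\ref{thm:sweeting}. Its root number is $+1$, by the parity theorem \cite{Ne}. By \cite{BFH} we can choose $K'$ as in Theorem~\ref{thm:sweeting} such that $L(g\otimes\chi_{K'},s)$ has a simple zero at $s=1$. By the theorems of Gross--Zagier and Kolyvagin--Logachev \cite{KL}, the twist has Selmer rank one, and hence so has $g$ over $K'$. Therefore $L(g,1)L'(g\otimes\chi_{K'},1)=L'(g/K',1)\ne0$.
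\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $g$ be as in Proposition~\ref{prop:Lvalue}. The class $\{0,\infty\}$ of level $\Gamma_0(N_g)$ has non-zero component in $\sigma_g$, so it is visible. Let $A\subset G_0$ be the diagonal torus. For a level $U$, let $e_U$ be the sum of the geodesics $\{0,\infty\}\times a$ on $Y_U$, where $a$ runs over $A(\Q)\backslash A(\A^f)/(U\cap A(\A^f))$. The pull-back of $\{0,\infty\}$ to a smaller level is a sum of translates of such torus orbits by elements of $G_0(\A^{f,p})$. After conjugating by one of these elements, we obtain an admissible level $U$ with
\begin{equation}\label{eq:winding}
e_U\otimes x_0^j\ne0\quad\text{in }M(U).
\end{equation}

We next find this class among the Fourier coefficients. As $U$ is admissible, we can choose $L$ and $N$ in Section~\ref{sec:theta} such that $N$ is as in the theorem and $x_0\in L_\ell$ for $\ell\nmid N$. Let $P\subset V$ be the plane of off-diagonal matrices. Let $\x$ be a basis of $P\cap L$, and put $T=Q(\x)$. Then $\HH_\x=\pm\{0,\infty\}$. The variety $\{(\y,t):tQ(\y)=T\}$ is homogeneous under $G$, with stabiliser $A\simeq\mathbb G_m$. By Hilbert's Theorem~90, $G(\Q)$ is transitive on its rational points.

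For $\ell\nmid N$, the group $\tilde U_\ell$ is transitive on the primitive pairs $\y\in L_\ell^2$ with $Q(\y)\in\Z_\ell^\times T$. Indeed, $\nu(\tilde U_\ell)=\Z_\ell^\times$, and Witt's theorem gives transitivity of the orthogonal group on the primitive pairs with $Q(\y)=T$. Moreover $Q(x_0)$ is a unit, so $P^\perp\cap L_\ell$ is not totally isotropic modulo $\ell$, and some reflection of $L_\ell$ fixes $\x$.

For $\ell\mid N$, the orbit $\tilde U_\ell\x$ is compact and open in the closed set $\{\y:Q(\y)\in\Z_\ell^\times T\}$. After shrinking $L$ at these primes and enlarging $N$, we can choose $\varphi$ to agree on these sets with the characteristic function of the orbits. Consider the part of the $T$-th coefficient of $\Theta_\varphi$ which comes from pairs that are primitive outside $N$. By the above, it equals $\pm e_U\otimes(\x u)^j$. Taking $u$ with $\x u=x_0$, we see from \eqref{eq:winding} that it is non-zero. The imprimitive pairs contribute primitive parts for matrices of smaller determinant and for other functions $\varphi$. By induction on $\det T$, it follows that $\Theta_\varphi\ne0$ for some $\varphi$.

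Let $M'\subset M(U)$ be the Hecke submodule generated by the coefficients of the formal form of Lemma~\ref{lem:theta}. Choose a non-zero linear map $M'/\m M'\to\F$ and apply it to these coefficients. The result is a non-zero formal form over $\F$. By Proposition~\ref{prop:formal} it is a Siegel cusp form of weight $(k,2)$. By Lemma~\ref{lem:hecke}, $T(\ell)$ acts on it by
$$\sum_{\Nm(\mathfrak l)=\ell}a_{\mathfrak l}=\tr\bar r(\Frob_\ell),\qquad\ell\nmid Np.$$
Let $F$ be a Hecke eigenform in this joint eigenspace. Then $\bar r_F$ and $\bar r$ have the same trace, so they are isomorphic, as $p>4$. The central character of $F$ is an even character $\psi$ with $\bar r\otimes\psi\simeq\bar r$. By (H) it is $1$ or $\chi_K$, and $\chi_K$ is odd. So $\psi=1$. \qed

\section{\bf Application to paramodularity}\label{sec:para}

We keep the hypotheses of Theorem~\ref{thm:main}. Call a prime $\ell\ne p$ \emph{regular} if the constituents of $\bar r|_{G_\ell}$ are four distinct characters and one of the following holds:
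\begin{enumerate}
\item[(i)] no two of them have ratio $\bar\epsilon$;
\item[(ii)] exactly one ordered pair has ratio $\bar\epsilon$, and this pair forms a non-split extension in $\bar r|_{G_\ell}$.
\end{enumerate}
For example, let $\ell\mid D$, and suppose that $\rb$ is unramified above $\ell$. Then $\ell$ is regular unless the Frobenius eigenvalues have ratio $1$ or $\ell^{\pm1}$.

We regard Siegel cusp forms over $\overline\F_p$ of all levels prime to $p$ as a representation of $\GSp_4(\A^{f,p})$. A form is \emph{paramodular of level} $\prod\ell^{n_\ell}$ if it is fixed by the paramodular groups $K(\ell^{n_\ell})$ of \cite{RS}.

\begin{thm}\label{thm:para}
Suppose that every prime dividing $D\Nm(\gN)$ is regular, and let $\mathfrak f$ be the Artin conductor of $\rb_f$ away from $p$. Then there is a Siegel cusp eigenform over $\overline\F_p$ of weight $(k,2)$ and paramodular level $D^2\Nm(\mathfrak f)$ whose Galois representation is $\Ind_K^\Q\rb_f$. If $\mathfrak f$ divides $\gN$, as is expected, then Conjecture~\ref{conj} holds for $f$.
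\end{thm}

The conductor of $\bar r$ is $D^2\Nm(\mathfrak f)$. So this follows from the next statement, which makes no assumption at the bad primes.

\begin{thm}\label{thm:local}
For each regular prime $\ell\mid D\Nm(\gN)$, let $n_\ell$ be at least the conductor exponent of $\bar r$ at $\ell$. Then the form $F$ of Theorem~\ref{thm:main} can be chosen unramified outside $D\Nm(\gN)$ and fixed by all these $K(\ell^{n_\ell})$.
\end{thm}

\begin{proof}
Auxiliary primes are regular, with conductor exponent zero, by Lemma~\ref{lem:aux}(a). So it is enough to treat one regular prime $\ell$ without changing the level elsewhere.

As in Section~\ref{sec:eigen}, lift the product of $F$ and a power of the Hasse invariant to characteristic zero, within the localisation at its Hecke eigenvalues. The Hasse invariant is fixed by $\GSp_4(\A^{f,p})$. So the representation of $\GSp_4(\Q_\ell)$ generated by $F$ is a quotient of a lattice in a finite sum of local components $\Pi_\ell$. Here each $\Pi$ is cuspidal of regular weight, with residual representation $\bar r$. For such $\Pi$ the Galois representation determines the $L$-parameter of $\Pi_\ell$. This is \cite[Theorem~3.5]{Mok}, which uses Arthur's classification.

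We have $H^1(\Q_\ell,\psi)=0$ for every character $\psi\ne1,\bar\epsilon$. So in case (i), a lift of $\bar r|_{G_\ell}$ is a sum of four characters. In case (ii) we have $\ell\not\equiv\pm1\bmod p$, and a lift is the sum of two characters and a twisted Steinberg parameter. Hence $\Pi_\ell$ is of type I or IIa in the notation of \cite{RS}. That is, it is induced from a character of the Borel subgroup, or from a twisted Steinberg representation of the Siegel parabolic. Let $\bar\Pi$ be induced from the reduction of these data. Its semisimplification depends only on $\bar r|_{G_\ell}$.

We claim that $\bar\Pi$ is irreducible; see \cite{Vi} for the facts used about modular representations. Its Jacquet module for the Borel subgroup consists of $8$ distinct characters in case (i), and of $4$ in case (ii). It embeds in the principal series $I(\xi)$ for one of these characters $\xi$. Any two of them are joined by a chain of simple reflections $s_\alpha$, at each step of which $\xi\circ\alpha^\vee\ne1,|\cdot|^{\pm1}$. For such a step $I(\xi)\simeq I(s_\alpha\xi)$, by the theory for $\GL_2$. By Frobenius reciprocity, every non-zero subrepresentation of $\bar\Pi$ therefore has the whole Jacquet module. The contragredient of $\bar\Pi$ has the same form. So, by Casselman's duality, every non-zero quotient of $\bar\Pi$ has a non-zero Jacquet module. The claim follows from exactness of the Jacquet functor.

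Thus all constituents of the representation generated by $F$ are isomorphic to $\bar\Pi$, and $\bar\Pi$ occurs in it as a subrepresentation. Taking Teichm\"uller lifts of the characters involved, we see that $\bar\Pi$ is also the reduction of a generic representation with trivial central character and the same conductor as $\bar r|_{G_\ell}$. That representation has a non-zero vector fixed by $K(\ell^{n_\ell})$, by \cite[Section~7.5]{RS}. Hence so has $\bar\Pi$, and we replace $F$ by this vector.

After treating all the primes, we choose an eigenform at the resulting level with the same eigenvalues at almost all primes. Its Galois representation is again $\bar r$.
\end{proof}

\begin{thebibliography}{BCGNT}

\bibitem[ACC+]{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le Hung, J.~Newton, P.~Scholze, R.~Taylor, J.~Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).

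\bibitem[Ao]{Ao} H.~Aoki, \emph{Estimating Siegel modular forms of genus 2 using Jacobi forms}, J. Math. Kyoto Univ. 40 (2000).

\bibitem[AS]{AS} A.~Ash, G.~Stevens, \emph{Modular forms in characteristic $\ell$ and special values of their $L$-functions}, Duke Math. J. 53 (1986).

\bibitem[BC]{BC} J.~Bella\"iche, G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem[BDP\c{S}]{BDPS} T.~Berger, L.~Demb\'el\'e, A.~Pacetti, M.~H.~\c{S}eng\"un, \emph{Theta lifts of Bianchi modular forms and applications to paramodularity}, J. London Math. Soc. 92 (2015).

\bibitem[BD]{BD} M.~Bertolini, H.~Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions}, Ann. of Math. 162 (2005).

\bibitem[BCGNT]{BCGNT} G.~Boxer, F.~Calegari, T.~Gee, J.~Newton, J.~Thorne, \emph{The Ramanujan and Sato--Tate conjectures for Bianchi modular forms}, Forum Math. Pi 13 (2025).

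\bibitem[BCGP]{BCGP} G.~Boxer, F.~Calegari, T.~Gee, V.~Pilloni, \emph{Modularity theorems for abelian surfaces}, arXiv:2502.20645.

\bibitem[Br]{Br} J.~H.~Bruinier, \emph{Vector valued formal Fourier--Jacobi series}, Proc. Amer. Math. Soc. 143 (2015).

\bibitem[BR]{BR} J.~H.~Bruinier, M.~Raum, \emph{Formal Siegel modular forms for arithmetic subgroups}, arXiv:2402.06572.

\bibitem[BFH]{BFH} D.~Bump, S.~Friedberg, J.~Hoffstein, \emph{Nonvanishing theorems for $L$-functions of modular forms and their derivatives}, Invent. Math. 102 (1990).

\bibitem[CG]{CG} F.~Calegari, D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).

\bibitem[CS]{CS} A.~Caraiani, P.~Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).

\bibitem[EZ]{EZ} M.~Eichler, D.~Zagier, \emph{The theory of Jacobi forms}, Birkh\"auser, 1985.

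\bibitem[EG]{EG} M.~Emerton, T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Studies 215, 2023.

\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fl]{Fl} M.~Flores, \emph{Modularity of formal Fourier--Jacobi series from a cohomological point of view}, arXiv:2411.12691.

\bibitem[FW]{FW} O.~Fouquet, X.~Wan, \emph{The Iwasawa main conjecture for universal families of modular motives}, arXiv:2107.13726.

\bibitem[FM]{FM} J.~Funke, J.~Millson, \emph{Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms}, Amer. J. Math. 128 (2006).

\bibitem[HST]{HST} M.~Harris, D.~Soudry, R.~Taylor, \emph{$l$-adic representations associated to modular forms over imaginary quadratic fields I}, Invent. Math. 112 (1993).

\bibitem[JLR]{JLR} J.~Johnson-Leung, B.~Roberts, \emph{Siegel modular forms of degree two attached to Hilbert modular forms}, J. Number Theory 132 (2012).

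\bibitem[KW]{KW} C.~Khare, J.-P.~Wintenberger, \emph{Serre's modularity conjecture (I)}, Invent. Math. 178 (2009).

\bibitem[KL]{KL} V.~Kolyvagin, D.~Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. 1 (1990).

\bibitem[Ko]{Ko} T.~Koshikawa, \emph{On the generic part of the cohomology of local and global Shimura varieties}, arXiv:2106.10602.

\bibitem[KM]{KM} S.~Kudla, J.~Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).

\bibitem[La]{Lan} K.-W.~Lan, \emph{Higher Koecher's principle}, Math. Res. Lett. 23 (2016).

\bibitem[Li]{Li} B.~Liehl, \emph{On the group $\SL_2$ over orders of arithmetic type}, J. Reine Angew. Math. 323 (1981).

\bibitem[Mo]{Mok} C.~P.~Mok, \emph{Galois representations attached to automorphic forms on $\GL_2$ over CM fields}, Compos. Math. 150 (2014).

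\bibitem[Ne]{Ne} J.~Nekov\'a\v r, \emph{On the parity of ranks of Selmer groups IV}, Compos. Math. 145 (2009).

\bibitem[Ri]{Ri} K.~Ribet, \emph{Congruence relations between modular forms}, Proc. ICM Warsaw 1983.

\bibitem[RS]{RS} B.~Roberts, R.~Schmidt, \emph{Local newforms for $\GSp(4)$}, Lecture Notes in Math. 1918, Springer, 2007.

\bibitem[Sc]{Sch} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[\c{S}e]{Sen} M.~H.~\c{S}eng\"un, \emph{On the integral cohomology of Bianchi groups}, Exp. Math. 20 (2011).

\bibitem[Se]{Se} J.-P.~Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. 92 (1970).

\bibitem[Sh]{Sh} J.~Shotton, \emph{The Breuil--M\'ezard conjecture when $l\ne p$}, Duke Math. J. 167 (2018).

\bibitem[Sw]{Sw} N.~Sweeting, \emph{Kolyvagin's conjecture, bipartite Euler systems, and higher congruences of modular forms}, arXiv:2012.11771.

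\bibitem[Ta]{Ta} S.~Takeda, \emph{Some local-global non-vanishing results for theta lifts from orthogonal groups}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem[Vi]{Vi} M.-F.~Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\ne p$}, Birkh\"auser, 1996.

\bibitem[We]{We} R.~Weissauer, \emph{Four dimensional Galois representations}, Ast\'erisque 302 (2005).

\bibitem[Zh1]{Zh1} W.~Zhang, \emph{Modularity of generating functions of special cycles on Shimura varieties}, thesis, Columbia University, 2009.

\bibitem[Zh2]{Zh2} W.~Zhang, \emph{Selmer groups and the indivisibility of Heegner points}, Camb. J. Math. 2 (2014).

\bibitem[Zw]{Zw} S.~Zwegers, \emph{Mock theta functions}, thesis, Utrecht University, 2002.

\end{thebibliography}
\end{document}
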